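\documentclass[a4paper]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ent}{\mathsf{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\w}{\mathbf{w}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Paucity in Vinogradov's mean value theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using the weak Bombieri--Lang conjecture, a proof of which has recently
been announced, we show that the system
$$
x_1^{k_j}+\cdots+x_s^{k_j}=y_1^{k_j}+\cdots+y_s^{k_j}\quad(1\leq j\leq t)
$$
has $O(X^{s-1/2+\ep})$ non-trivial solutions in positive integers up to
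$X$, whenever the exponents are distinct, one of them exceeds $2$, and
$s<k_1+\cdots+k_t$. This covers the whole subcritical range of
Vinogradov's mean value theorem. Without any hypothesis, we determine
exactly when the trivial solutions dominate the $d$-dimensional
Vinogradov system of degree $k$, for all $d\geq 3$ and $k\geq 400$.
\end{abstract}

\section{Introduction}

This note is concerned with the paucity problem, which asks for a proof
that almost all solutions of a symmetric Diophantine system are the
obvious ones. Fix positive integers $k_1<\cdots<k_t$, with sum $K$, and
consider the solutions of
\begin{equation}\label{sys}
x_1^{k_j}+\cdots+x_s^{k_j}=y_1^{k_j}+\cdots+y_s^{k_j}\quad(1\leq j\leq t)
\end{equation}
in positive integers not exceeding a large integer $X$. A solution is
called trivial if the $y_i$ are a rearrangement of the $x_i$. There are
$s!X^s+O(X^{s-1})$ of these, and we let $\mathcal{N}_s(X)$ count the rest.

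For $s>K$ the pigeonhole principle produces $\gg X^{2s-K}$ solutions, so
that most solutions are non-trivial. At $s=K$ the circle method predicts
$\gg X^s$ non-trivial solutions. The range of interest is therefore $s<K$.
The best known case is Vinogradov's system, with exponents $1,\ldots,k$.
Here Bourgain, Demeter and Guth \cite{bdg} and Wooley \cite{nested} have
shown that
$$
\mathcal{N}_s(X)\ll X^{s+\ep}\quad (s\leq k(k+1)/2),
$$
and it is conjectured that
\begin{equation}\label{conj}
\mathcal{N}_s(X)=o(X^s)\quad (s<k(k+1)/2).
\end{equation}
Newton's identities give $\mathcal{N}_s(X)=0$ for $s\leq k$, and Vaughan
and Wooley \cite{v-w} proved \eqref{conj} for $s=k+1$. We know of no
published case with $s\geq k+2$; see Wooley \cite[\S1]{paucity} for a
discussion. For other exponents, Browning and Heath-Brown \cite{b-hb}
completed the proof of paucity for $t=2$, $s=3$ and $k_2\geq3$. Salberger
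and Wooley \cite{s-w} treated systems whose degrees are very large in
terms of $s$, their condition for a single equation being
$k_1\geq(2s-1)^{4s}$.

Our first result depends on the weak Bombieri--Lang conjecture over $\Q$.
\begin{quote}
(BL)\quad On a variety of general type over $\Q$, of positive dimension,
the rational points are not Zariski dense.
\end{quote}
According to Huang and Yu \cite[\S1]{h-y}, Davidson and Wooley
\cite[Theorem 1.1]{d-w} now state (BL) as a theorem, deducing it from
another very recent preprint. We have not checked that proof, and so we
display (BL) as a hypothesis.

\begin{thm}\label{t1}
Assume {\rm(BL)}. Let $\ep>0$, and suppose that $k_t\geq3$ and $s<K$. Then
$$
\mathcal{N}_s(X)\ll X^{s-\frac12+\ep}.
$$
\end{thm}

Thus (BL) gives \eqref{conj} in full, the cases $k\leq2$ being trivial. It
also shows that almost all equal sums of $s$ positive $k$-th powers are
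trivial as soon as $s<k$.

Our second result is unconditional, and concerns the Parsell--Vinogradov
system. For $\x\in\Z^d$ let $\Phi(\x)\in\Z^N$ list the monomials in $\x$ of
degrees $1,\ldots,k$, and let $\mathcal{M}_s(X)$ be the number of
non-trivial solutions of
\begin{equation}\label{pv}
\Phi(\x_1)+\cdots+\Phi(\x_s)=\Phi(\y_1)+\cdots+\Phi(\y_s)
\end{equation}
with $\x_i,\y_i\in\{1,\ldots,X\}^d$. Put
$$
\kappa_j=j\binom{k+j}{j+1},\qquad
s_0=\min_{d/2<j\leq d}\frac{\kappa_j+j-d}{2j-d}.
$$
Here $\kappa_j$ is the sum of the degrees of the monomials of degree at
most $k$ in $j$ variables. Guo and Zhang \cite{g-z} have proved that
$$
\mathcal{M}_s(X)\ll X^{ds+\ep}\quad(s\leq s_0),
$$
and a lower bound of Parsell, Prendiville and Wooley
\cite[Theorem 1.2]{ppw} shows that this range cannot be enlarged. We are
not aware of an asymptotic formula in this range, beyond what follows from
the one-dimensional results for $s\leq k+1$.

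\begin{thm}\label{t2}
Let $d\geq3$ and $k\geq400$. Then there exists $\delta=\delta(d,k)>0$ such
that
$$
\mathcal{M}_s(X)\ll X^{ds-\delta}
$$
for every $s<s_0$. For every $s\geq s_0$ one has
$\mathcal{M}_s(X)\gg X^{ds}$.
\end{thm}

Hence \eqref{pv} has $(s!+o(1))X^{ds}$ solutions if and only if $s<s_0$.
When $d=3$, for example, this condition reads $s\leq k(k+1)(k+2)/3-2$. The
number $400$ has not been optimised, but some restriction is needed: for
$k=2$ and $s=3$ the formula $\y_i=\frac23(\x_1+\x_2+\x_3)-\x_i$ gives
$\gg X^{3d}$ non-trivial solutions. Neither theorem addresses $d=2$.
Implied constants throughout may depend on the system and on $\ep$.

For Theorem \ref{t1} we show that almost all solutions lie on a small
number of varieties of dimension at most $s$. Only the linear ones can
hold many integer points, and these carry only trivial solutions. The
geometric facts that this requires are proved in the final section. For
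Theorem \ref{t2} we show that, if paucity first failed at $s$, then any
$s-1$ of the points in a random non-trivial solution would be almost
independent. Confining some of the points to linear spaces then produces a
small set which is nearly preserved by many translations $\Phi(\z)$, and
this is incompatible with a high moment estimate.

\section{Proof of Theorem \ref{t1}}

Write $z_1,\ldots,z_{2s}$ for the variables in \eqref{sys}, so that the
equations become $\sum_i a_iz_i^{k_j}=0$ with $a_i=\pm1$. Given $m$ signs
$a_1,\ldots,a_m$, define $\Psi:\A^m\to\A^t$ by
$$
\Psi(\z)=\Big(\sum_{i=1}^m a_iz_i^{k_j}\Big)_{1\leq j\leq t}.
$$
The fibres of $\Psi$ need not be of general type. The next result says
that a product of twelve of them becomes so, once one more equation is
imposed.

\begin{lemma}\label{gt}
Suppose that $k_t\geq3$ and $t<m\leq K$. Then there is an integer
polynomial $Q$ of degree at most $6$, in $12m$ variables, such that the map
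$$
\Pi(\z^{(1)},\ldots,\z^{(12)})=
\big(\Psi(\z^{(1)}),\ldots,\Psi(\z^{(12)}),
Q(\z^{(1)},\ldots,\z^{(12)})\big)
$$
from $\A^{12m}$ to $\A^{12t+1}$ is dominant, and every component of its
geometric generic fibre is of general type.
\end{lemma}

We also need to know the linear spaces of solutions.

\begin{lemma}\label{lin}
Suppose that $k_t\geq3$. If an affine linear space of dimension $s$ in
$\C^{2s}$ consists of solutions of \eqref{sys}, then all of its positive
integer points are trivial solutions.
\end{lemma}

Both lemmas are unconditional, and we postpone their proofs to
\S\ref{geom}. The hypothesis (BL) enters through Abramovich's fibred power
theorem \cite{abr}.

\begin{lemma}\label{fp}
Let $\mathcal{Y}\to T$ be a dominant morphism of geometrically integral
varieties over $\Q$. Suppose that the generic fibre is geometrically
integral, of positive dimension and of general type. Then, for some $r$,
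the main component of the $r$-fold fibre product of $\mathcal{Y}$ over $T$
has a dominant rational map to a variety of general type and of positive
dimension.
\end{lemma}

The map in question is the $r$-pointed birational moduli map. It is
canonical, and hence defined over $\Q$. From Lemma \ref{fp} we derive a
uniformity statement, by the method of Caporaso, Harris and Mazur
\cite{chm} and of Abramovich and Voloch \cite{a-v}.

\begin{lemma}\label{unif}
Assume {\rm(BL)}, and let $\Pi$ be as in Lemma \ref{gt}. Then there are a
non-zero polynomial $G$ over $\Q$ and a constant $C$ such that each fibre
of $\Pi$ has at most $C$ rational points with $G\neq0$.
\end{lemma}

\begin{proof}
Suppose not, and list the non-zero rational polynomials as
$G_1,G_2,\ldots$. For each $i$ there are distinct rational points
$P_{i,1},\ldots,P_{i,i}$ in a single fibre, at which
$G_1\cdots G_i\neq0$. Let $\Q^*$ be a non-principal ultrapower of $\Q$.
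The sequences $P_j=(P_{i,j})_{i\geq j}$ define infinitely many distinct
points of $\A^{12m}(\Q^*)$, with a common image $b$ under $\Pi$. Each
$P_j$ has algebraically independent coordinates over $\Q$. Thus $b$ is
generic, and $P_j$ is a generic point, over $\overline{\Q(b)}$, of a
component of $\Pi^{-1}(b)$.

Let $Y$ be a component of positive dimension of the Zariski closure of the
$P_j$ over $\Q^*$. Then $Y(\Q^*)$ is dense in $Y$, so that $Y$ is
geometrically integral. It is standard that any subvariety through a very
general point of a complex variety of general type is again of general
type. Choose $P_j\in Y$, and a finitely generated field $F\subset\Q^*$
over which $Y$ and $P_j$ are defined. Since $P_j$ is generic, we may embed
$F$ in $\C$ so that $P_j$ becomes a very general point of its component of
$\Pi^{-1}(b)$. Hence $Y$ is of general type.

As $\Q$ is algebraically closed in $\Q^*$, we have $F=\Q(T)$ with $T$
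geometrically integral, and $Y$ is the generic fibre of a family over $T$.
Lemma \ref{fp} gives a dominant rational map $Y^r\dashrightarrow W$ of
$\Q$-schemes, with $W$ of general type and of positive dimension. By (BL)
some dense open set $W_0\subseteq W$ has no rational point. Its inverse
image is a non-empty open subset of $Y^r$, and therefore contains a point
of $Y(\Q^*)^r$. Thus $W_0(\Q^*)\neq\emptyset$. By \L o\'s's theorem we get
$W_0(\Q)\neq\emptyset$, which is a contradiction.
\end{proof}

For a single equation, Davidson and Wooley \cite{d-w} have already used
(BL) to bound the number of representations outside a fixed hypersurface;
their estimate is quoted in \cite[Theorem C]{h-y}. Lemmas \ref{gt} and
\ref{unif} play the same role for systems. We know \cite{d-w} only through
\cite{h-y}, and the arguments may well overlap.

We can now prove the theorem. Fix a set $I$ of $m=s+1\leq K$ indices,
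write $\z_I=(z_i)_{i\in I}$, and form $\Psi$ with the corresponding signs.
We claim that, with $O(X^{s-1/2})$ exceptions, the solutions of
\eqref{sys} lie on $O(\log X)$ hypersurfaces $g(\z_I)=0$ of bounded degree.

Note that the $s-1$ variables outside $I$ determine $\Psi(\z_I)$. If
$m\leq t$, let $g$ be the Jacobian determinant of the first $m$ components
of $\Psi$, which is a non-zero polynomial. By B\'ezout's theorem there are
$O(X^{s-1})$ solutions with $g(\z_I)\neq0$, and the claim follows.

Suppose then that $m>t$, and let $G$ be as in Lemma \ref{unif}, of degree
$D$. Let $\mathcal{S}$ be a set of solutions such that no non-zero
polynomial in $\z_I$ of degree at most $D$ vanishes on more than half of
$\mathcal{S}$. Select twelve elements of $\mathcal{S}$ in turn, and
substitute their vectors $\z_I$ into the twelve blocks of variables in
$G$. At each step at least half of the choices leave a non-zero
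polynomial, since it is enough that one coefficient should survive. We
thus obtain at least $(\#\mathcal{S}/2)^{12}$ selections with $G\neq0$. On
the other hand there are at most $X^{12(s-1)}$ choices for the variables
outside $I$, and $O(X^6)$ choices for the value of $Q$. These determine
the value of $\Pi$, and so account for at most $C$ selections each. It
follows that
$$
\#\mathcal{S}\leq C_1X^{s-1/2},
$$
for a constant $C_1$. Any larger set of solutions therefore has more than
half of its elements on one hypersurface $g(\z_I)=0$ of degree at most
$D$. Removing these elements and repeating $O(\log X)$ times proves the
claim.

Now apply the claim to every $I$. Apart from $O(X^{s-1/2})$ exceptions,
the solutions lie in $(\log X)^{O(1)}$ algebraic sets, each defined by
\eqref{sys} and one equation $g_I(\z_I)=0$ for every $I$. By B\'ezout's
theorem such a set has $O(1)$ geometrically irreducible components, of
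bounded degree. On each component any $s+1$ coordinates are algebraically
dependent, so that the dimension is at most $s$.

Pila \cite{pila} has shown that a geometrically irreducible variety in
$\A^n$, of dimension $r\geq1$ and degree $e$, contains
$$
O_{n,e,\ep}(X^{r-1+1/e+\ep})
$$
integer points of height at most $X$. Each component therefore contributes
$O(X^{s-1/2+\ep})$, unless it is linear of dimension $s$. In the latter
case Lemma \ref{lin} shows that it contributes nothing to
$\mathcal{N}_s(X)$. Theorem \ref{t1} follows.

\section{Proof of Theorem \ref{t2}}

Let $d\geq3$ and $k\geq400$. For $\alpha\in[0,1]^N$ we write
$$
f(\alpha)=\sum_{\x\in\{1,\ldots,X\}^d}e(\alpha\cdot\Phi(\x)),
$$
where $e(u)=e^{2\pi iu}$. Our one deep input is the theorem of Guo and
Zhang.

\begin{lemma}\label{gz}
For every real $u\geq1$ we have
$$
\int|f|^{2u}\ll X^{du+\ep}+\sum_{j=1}^dX^{(2u-1)j+d-\kappa_j+\ep}.
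$$
\end{lemma}

For integral $u$ this is \cite[Theorem 1.1]{g-z}. It is deduced there from
the decoupling inequality \cite[Theorem 1.2]{g-z}, and both that
inequality and the deduction are valid for all real exponents $2u\geq2$.
In particular
\begin{equation}\label{sub}
\int|f|^{2u}\ll X^{du+\ep}\quad(1\leq u\leq s_0).
\end{equation}

We shall also use one much larger moment. Put
$$
c=\lfloor d/3\rfloor,\qquad h=d-c,\qquad q=\kappa_{h+1}-\kappa_h+1,
$$
so that $d/5\leq c\leq d/3$ and $2h-d\geq d/3$. Since
$$
\frac{\kappa_{h+1}}{\kappa_h}=\frac{(h+1)(k+h+1)}{h(h+2)}\geq1+\frac kd,
$$
and since $j=h$ is allowed in the definition of $s_0$, we have
\begin{equation}\label{num}
q-1\geq k\kappa_h/d,\qquad ds_0\leq3\kappa_h.
\end{equation}
The difference $\kappa_{j+1}-\kappa_j$ is the sum of the degrees of the
monomials that involve the last of $j+1$ variables, and so it increases
with $j$. Hence $(q-1)j-\kappa_j$ is greatest at $j=h$. Moreover
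$q(h-d/2)\geq k\kappa_h/6\geq\kappa_h$. Lemma \ref{gz} therefore gives
\begin{equation}\label{high}
\int|f|^q\ll X^{qh+c-\kappa_h+\ep}.
\end{equation}

The lower bound in the theorem follows from the construction in
\cite{ppw}. We have $\kappa_d\geq\kappa_h+c(q-1)>3\kappa_h\geq ds_0$, so
that the minimum defining $s_0$ occurs at some $j<d$. By Cauchy's
inequality there are $\gg X^{d-j+2sj-\kappa_j}$ solutions in which all the
points share their last $d-j$ coordinates. For $s\geq s_0$ this is
$\gg X^{ds}$, whereas only $O(X^{d-j+sj})=o(X^{ds})$ of these solutions
are trivial.

We prove the upper bound by induction on $s$. For $s\leq k$ we have
$\mathcal{M}_s(X)=0$, on applying Newton's identities to the values of a
generic linear form. Suppose then that $k<s<s_0$, and that
$\mathcal{M}_{s-1}(X)\ll X^{d(s-1)-\delta}$ for some $\delta>0$. There are
$O(X^{ds-\delta})$ non-trivial solutions in which some $\x_i$ equals some
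$\y_j$. By H\"older's inequality and \eqref{sub}, the number of solutions
with a repeated point on one side is
$$
\ll\int|f(2\alpha)|\,|f(\alpha)|^{2s-2}\,d\alpha\ll X^{ds-d/2+\ep}.
$$
Let $\mathcal{R}$ be the set of solutions whose $2s$ points are distinct.
It is enough to derive a contradiction from the assumption that
\begin{equation}\label{big}
\#\mathcal{R}\geq X^{ds-o(1)}
\end{equation}
as $X\to\infty$ along some sequence.

Choose an element of $\mathcal{R}$ uniformly at random. We write $\ent$
for Shannon entropy, with logarithms to base $X$. If $Y$ is a list of $n$
of the $2ds$ integer coordinates of the solution, we put
$$
\Delta(Y)=n-\ent(Y).
$$
This is non-negative, and it cannot decrease when $Y$ is enlarged.

\begin{lemma}\label{ind}
If $Y$ consists of $l$ of the $2s$ points, then
$$
\Delta(Y)\leq d\max\{0,l-s+1\}+o(1).
$$
\end{lemma}

\begin{proof}
Since both $\Delta$ and $\ent$ are monotone, we may suppose that $l=s-1$.
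Fix $0<\eta\leq\delta$, and let $\mathcal{E}$ be the set of values that
$Y$ takes with probability exceeding $X^{-dl+\eta}$, so that
$\#\mathcal{E}\leq X^{dl-\eta}$. We show that $Y\in\mathcal{E}$ with
probability $o(1)$. This gives $\ent(Y)\geq dl-\eta-o(1)$, which suffices
because $\eta$ is arbitrary.

Let $a_1,\ldots,a_l=\pm1$ record the sides of \eqref{pv} on which the
points of $Y$ lie, and put
$$
F(\alpha)=\sum_{(\w_1,\ldots,\w_l)\in\mathcal{E}}
e\Big(\alpha\cdot\sum_ia_i\Phi(\w_i)\Big).
$$
Then $\int|F|^2$ counts the pairs of elements of $\mathcal{E}$ with
$\sum a_i\Phi(\w_i)=\sum a_i\Phi(\w_i')$. On moving the negative terms
across, each pair gives a solution of \eqref{pv} with $s-1$ in place of
$s$. If this solution is trivial then the $\w_i'$ are a rearrangement of
the $\w_i$, because the $\w_i$ are distinct. Hence
$$
\int|F|^2\leq l!\,\#\mathcal{E}+\mathcal{M}_{s-1}(X)\ll X^{d(s-1)-\eta}.
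$$

The number of solutions with $Y\in\mathcal{E}$ is at most
$\int|F||f|^{s+1}$. Put $\theta=\eta/(4s+4)$, and let $\mathfrak{M}$ be
the set on which $|f|>X^{d/2+\theta}$. The complement of $\mathfrak{M}$
contributes
$$
\ll X^{(d/2+\theta)(s+1)}X^{(d(s-1)-\eta)/2}=X^{ds-\eta/4}.
$$
By counting solutions we have $\int|Ff|^2\leq\int|f|^{2s}$. Thus Cauchy's
inequality and \eqref{sub} show that $\mathfrak{M}$ contributes at most
$$
\Big(\int|f|^{2s}\Big)^{1/2}
\Big(X^{-(d+2\theta)(s_0-s)}\int|f|^{2s_0}\Big)^{1/2}
\ll X^{ds-\theta(s_0-s)+\ep}.
$$
Both contributions are $o(\#\mathcal{R})$, by \eqref{big}.
\end{proof}

We now divide up the points of our random solution. Put
$$
A=(\x_1,\ldots,\x_{s-30}),\qquad A'=(\y_1,\ldots,\y_{s-30}),\qquad
\z=\x_s,
$$
and call the remaining points $\w_1,\ldots,\w_{59}$. The next result
allows us to confine each $\w_i$ to a linear space of dimension $h$, while
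leaving $\z$ almost free. The comparison with random erasures in its proof
is an idea of Samorodnitsky \cite{sam}; see also \cite[Theorem 20]{p-w}.

\begin{lemma}\label{freeze}
There is a list $U$, consisting of $c$ coordinates from each of
$\w_1,\ldots,\w_{59}$, such that
$$
\ent(\z\mid A,U)+\ent(\z\mid A',U)\geq\tfrac{61}{32}d-o(1).
$$
\end{lemma}

\begin{proof}
Choose disjoint lists $U_{i,1},U_{i,2},U_{i,3}$, each of $c$ coordinates
of $\w_i$. For any list $Y$ disjoint from $\w_i$, the submodularity of
entropy gives
$$
\sum_{a=1}^3\big(\Delta(Y,U_{i,a})-\Delta(Y)\big)
\leq\Delta(Y,\w_i)-\Delta(Y),
$$
or equivalently
\begin{equation}\label{swap}
\tfrac13\sum_{a=1}^3\Delta(Y,U_{i,a})
\leq\tfrac23\Delta(Y)+\tfrac13\Delta(Y,\w_i).
\end{equation}
Form $U$ by taking one of the three lists for each $i$, independently and
uniformly at random. Let $T\subseteq\{1,\ldots,59\}$ contain each index
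independently with probability $1/3$. Applying \eqref{swap} for each $i$
in turn, and then Lemma \ref{ind}, we obtain
$$
\E_U\,\Delta(A,\z,U)\leq\E_T\,\Delta\big(A,\z,(\w_i)_{i\in T}\big)
\leq d\,\E_T\max\{0,\#T-28\}+o(1).
$$
Since $\max\{0,n\}\leq2^{n-1}$ for every integer $n$, and $(8/9)^6<1/2$,
the last expectation is at most
$$
2^{-29}(4/3)^{59}=\tfrac32(8/9)^{30}<\tfrac3{64}.
$$
The same holds with $A'$ in place of $A$. Hence some $U$ satisfies
$$
\Delta(A,\z,U)+\Delta(A',\z,U)\leq\tfrac3{32}d+o(1).
$$
It remains to note that $\ent(\z\mid A,U)\geq d-\Delta(A,\z,U)$, and
similarly for $A'$.
\end{proof}

The final ingredient converts entropy into a lower bound for a moment of
$f$.

\begin{lemma}\label{grow}
Let $W\in\Z^N$ and $\z\in\{1,\ldots,X\}^d$ be random vectors, and put
$W'=W+\Phi(\z)$. If $W$ and $W'$ each take at most $M$ values, then
$$
X^{q(\ent(\z\mid W)+\ent(\z\mid W'))/2}\leq M\int|f|^q.
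$$
\end{lemma}

\begin{proof}
Let $\pi,\pi'$ and $\lambda$ be the mass functions of $W,W'$ and $(W,\z)$.
Since $\ent(W,\z)=\ent(W',\z)$, Jensen's inequality gives
$$
S:=\sum_{v,\x}\sqrt{\pi(v)\pi'(v+\Phi(\x))}
\geq\E\,\frac{\sqrt{\pi(W)\pi'(W')}}{\lambda(W,\z)}
\geq X^{(\ent(\z\mid W)+\ent(\z\mid W'))/2}.
$$
Let $\phi$ be the product of the Fourier transforms of $\sqrt{\pi}$ and
$\sqrt{\pi'}$. Cauchy's inequality and Parseval's identity give
$\|\phi\|_1\leq1$ and $\|\phi\|_\infty\leq M$. Thus
$S\leq\int|f\phi|\leq M^{1/q}\|f\|_q$, by H\"older's inequality.
\end{proof}

Take $U$ from Lemma \ref{freeze}. By averaging, we may condition on a
value of $U$ for which
$$
\ent(\z\mid A)+\ent(\z\mid A')\geq\tfrac{61}{32}d-o(1),
$$
all entropies now referring to the conditional distribution. Let
$\mathbf{m}$ list, for each $i\leq59$, the monomials of degrees
$1,\ldots,k$ in the $h$ remaining coordinates of $\w_i$. It takes its
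values in a box $\mathcal{P}$ of bounded dimension with $X^{59\kappa_h}$
integer points. Writing $\sigma(A)$ for the sum of $\Phi$ over the points
of $A$, we may express \eqref{pv} as
$$
\sigma(A)+\Phi(\z)+\Lambda\mathbf{m}+\mathbf{v}=\sigma(A'),
$$
where the integer matrix $\Lambda$ and the integer vector $\mathbf{v}$ are
not random. Let $\mathbf{g}$ be uniform on the integer points of
$\mathcal{P}$, independently of the solution, and put
$$
W=\sigma(A)+\Lambda(\mathbf{g}+\mathbf{m})+\mathbf{v},\qquad
W'=\sigma(A')+\Lambda\mathbf{g}.
$$
Then $W'=W+\Phi(\z)$. Since $\mathbf{g}+\mathbf{m}$ takes
$O(X^{59\kappa_h})$ values, each of $W$ and $W'$ takes
$O(X^{d(s-30)+59\kappa_h})$ values. For the same reason
$$
\ent(\z\mid W)\geq\ent(\z\mid A,\mathbf{g}+\mathbf{m})
\geq\ent(\z\mid A)-\ent(\mathbf{g}+\mathbf{m})+\ent(\mathbf{g})
\geq\ent(\z\mid A)-o(1),
$$
while $\ent(\z\mid W')\geq\ent(\z\mid A',\mathbf{g})=\ent(\z\mid A')$. On
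combining Lemma \ref{grow} with \eqref{high}, and letting $X\to\infty$, we
find that
$$
\tfrac{61}{64}dq\leq qh+c-\kappa_h+d(s-30)+59\kappa_h.
$$
By \eqref{num} this implies that
$$
\Big(\frac15-\frac3{64}\Big)k\kappa_h\leq q\Big(c-\frac{3d}{64}\Big)
\leq ds+58\kappa_h\leq61\kappa_h.
$$
Hence $k\leq398$. This contradiction refutes \eqref{big}, and Theorem
\ref{t2} is proved.

\section{Geometry of diagonal varieties}\label{geom}

It remains to prove Lemmas \ref{gt} and \ref{lin}. We write $k=k_t\geq3$.
The fibres of $\Psi$ may be badly singular at infinity, so that the
adjunction formula does not apply to them directly. Instead we control the
canonical class by a $p$-adic volume. The estimate for this volume adapts
the treatment of the singular integral in Tarry's problem by Arkhipov,
Chubarikov and Karatsuba \cite{ack}. In what follows $|\cdot|$ is the
$p$-adic maximum norm, and implied constants may depend on $p$.

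\begin{lemma}\label{vol}
Let $m\leq K$, let $p>k$ be prime, and let $R\geq1$ be a power of $p$. Then
$$
\operatorname{vol}\{\z\in\Q_p^m:|\z|\leq R,\ |\Psi(\z)|\leq1\}\ll R^{1/3}.
$$
\end{lemma}

\begin{proof}
Let $\psi$ be an additive character of $\Q_p$ with kernel $\Z_p$. For
$\beta\in\Z_p^t$ put
$$
P(z)=\sum_{j=1}^t\beta_jz^{k_j},\qquad
I(\beta)=\int_{|z|\leq R}\psi(P(z))\,dz.
$$
By orthogonality the volume is at most
$\int_{\Z_p^t}|I(\beta)|_\infty^m\,d\beta$, where $|\cdot|_\infty$ is the
complex modulus.

We consider discs in $\{|z|\leq R\}$ whose radii are powers of $p$. Call a
disc with centre $z$ and radius $\rho$ \emph{flat} if
$|P^{(j)}(z)|\rho^j\leq1$ for $1\leq j\leq k$. This does not depend on the
choice of centre. Let $\rho(\beta)$ be the largest radius of a flat disc,
and note that $\rho(\beta)\geq1$ since $\Z_p$ is flat. We claim that
\begin{equation}\label{osc}
|I(\beta)|_\infty\leq kp\rho(\beta).
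\end{equation}
We may suppose that $\rho(\beta)<R$, so that $\beta\neq0$. Divide the
range of integration into discs of radius $\rho=p\rho(\beta)$, none of
which is flat. With at most $k-1$ exceptions, the centre $z$ of such a
disc is at distance greater than $\rho$ from every root of $P'$ in
$\overline{\Q}_p$. Let $|\varpi|=\rho$. On factorising $P'$ and
integrating, we then see that
$$
P(z+\varpi u)=P(z)+P'(z)\varpi g(u),\qquad g(u)\in u+p\Z_p[u].
$$
The disc is not flat, whence $|P'(z)\varpi|>1$. As $g$ is an isometry of
$\Z_p$ onto itself, the integral over the disc vanishes. This proves
\eqref{osc}.

The volume is therefore $\ll\sum\rho^K\mu$, where the sum is over all
discs of radius $\rho\geq1$, and $\mu$ is the measure of the set of
$\beta\in\Z_p^t$ for which the disc is flat. For a disc containing $0$ we
have $\mu=\rho^{-K}$, so that these discs contribute $O(\log2R)$. On any
other disc $|z|$ has a constant value $Z>\rho$, and there are at most
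$Z/\rho$ discs for each pair $Z,\rho$. Now
$$
z^jP^{(j)}(z)=\sum_{i=1}^tk_i(k_i-1)\cdots(k_i-j+1)\,\beta_iz^{k_i}
\quad(1\leq j\leq t),
$$
and the integer matrix appearing here is non-singular, by Vandermonde's
formula. Hence
$$
\mu\ll Z^{-K}(Z/\rho)^{t(t+1)/2}=\rho^{-K}(\rho/Z)^{K-t(t+1)/2}.
$$
If $K>t(t+1)/2$, the total is thus $O((\log2R)^2)$.

In the remaining case the exponents are $1,\ldots,k$. The passage from
$\beta$ to the numbers $b_j=P^{(j)}(z)/j!$ then preserves measure. Once
$b_1,\ldots,b_{k-1}$ are fixed, the condition
$\beta_1=\sum_jjb_j(-z)^{j-1}\in\Z_p$ confines $b_k$ to a disc of radius
$Z^{1-k}$. Hence $\mu\leq\rho^{-K}\min\{1,\rho^kZ^{1-k}\}$, and these
discs contribute
$$
\ll\sum_{Z\leq R}\ \sum_{\rho<Z}\min\{Z/\rho,\ \rho^{k-1}Z^{2-k}\}
\ll\sum_{Z\leq R}Z^{1/k}\ll R^{1/3},
$$
since $Z$ and $\rho$ run over powers of $p$.
\end{proof}

By rescaling $\z$, the lemma remains true if $|\Psi(\z)|$ is bounded by
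any fixed constant in place of $1$.

We turn to Lemma \ref{gt}. Put $n=12m$, and let
$\Psi_{12}:\A^n\to\A^{12t}$ be the product of twelve copies of $\Psi$. Its
Jacobian matrix generically has rank $12t$, so that it is dominant. Take
the closure of its graph in $\mathbb{P}^n\times\A^{12t}$, and let
$\mathcal{V}$ be a projective resolution of this closure over $\Q$ which
is an isomorphism above the graph. Then $\A^n$ is open in $\mathcal{V}$,
and $\Psi_{12}$ extends to a projective morphism on $\mathcal{V}$. The
complement of $\A^n$ is the support of the pull-back $H$ of the hyperplane
at infinity. Let $\omega=dz_1\wedge\cdots\wedge dz_n$. We claim that
\begin{equation}\label{eff}
\operatorname{div}(\omega)+5H\geq0.
\end{equation}

Let $E$ be a component of $H$, with multiplicity $e\geq1$, and let $b$ be
the order of $\omega$ along $E$. Choose an algebraic point of $E$ at which
the support of $H$ is smooth. This point is defined over $\Q_p$ for
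infinitely many primes $p$, and we fix one with $p>k$. Near the point
there are $p$-adic analytic coordinates $\tau_1,\ldots,\tau_n$ in which
$E$ is given by $\tau_1=0$, and in which
$$
|\z|\ll|\tau_1|^{-e},\qquad|\Psi_{12}(\z)|\ll1,\qquad
|\omega|\gg|\tau_1|^b\,d\tau_1\cdots d\tau_n.
$$
For a large power $T$ of $p$, the part of this neighbourhood with
$|\tau_1|=1/T$ is a subset of $\Q_p^n$ of volume $\gg T^{-b-1}$. Lemma
\ref{vol}, applied to each of the twelve blocks, shows that this volume is
$\ll(T^{e/3})^{12}$. Hence $b\geq-4e-1\geq-5e$, which proves \eqref{eff}.

Let $F$ be an algebraic closure of the function field of $\A^{12t}$, and
let $V$ be the generic fibre of $\mathcal{V}$, taken over $F$. Then $V$ is
smooth and projective, of pure dimension $12(m-t)\geq12$. By \eqref{eff}
the class $K_V+5H$ contains an effective divisor supported on $H$, where
$K_V$ is the canonical class. The polynomials of degree at most $6$ cut
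out a subsystem of $|6H|$ without base points. By Bertini's theorem, those
in a dense open set $\Omega$ define a non-empty smooth divisor $Z$ with no
component inside $H$. For such a divisor, adjunction gives
$$
K_Z=(K_V+5H)|_Z+H|_Z.
$$
On each component of $Z$ the first term is effective. The second is big,
because the component maps birationally onto its image in $\mathbb{P}^n$.
Every component of $Z$ is therefore of general type.

Integer polynomials are Zariski dense, so we may choose $Q\in\Omega$ with
integer coefficients. If $\gamma$ is transcendental over $F$, then
$Q-\gamma$ also lies in $\Omega$. The affine part of the divisor
$Q=\gamma$ is the generic fibre of $\Pi=(\Psi_{12},Q)$, and Lemma \ref{gt}
follows.

Lastly we prove Lemma \ref{lin}. That a Fermat hypersurface contains only
the obvious linear spaces of middle dimension was observed in
\cite[\S3]{b-hb}; we give a short argument for the affine version. Choose
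$s$ of the coordinates as parameters $u_1,\ldots,u_s$ on the linear space,
the others being polynomials $L_1,\ldots,L_s$ of degree at most $1$ in
these. The equation of degree $k$ becomes an identity
$$
\sum_{i=1}^sa_iu_i^k=-\sum_{i=1}^sa_i'L_i^k,\qquad a_i,a_i'=\pm1.
$$
Taking Hessian determinants, we obtain
$$
(u_1\cdots u_s)^{k-2}
=\pm\det(\partial L_i/\partial u_j)^2\,(L_1\cdots L_s)^{k-2}.
$$
Since $k\geq3$, unique factorisation allows us to relabel so that
$L_i=\lambda_iu_i$ for each $i$. The identity then gives
$a_i+a_i'\lambda_i^k=0$. If the space has a positive point, then every
$\lambda_i$ is positive, whence $\lambda_i=1$ and $a_i'=-a_i$. The
variables are thus equal in pairs, with one member of each pair on either
side of \eqref{sys}, as required.

\begin{thebibliography}{99}

\bibitem{abr} D. Abramovich, A high fibered power of a family of varieties
of general type dominates a variety of general type. {\em Invent. Math.}
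{\bf 128} (1997), 481--494.

\bibitem{a-v} D. Abramovich and J.F. Voloch, Lang's conjectures, fibered
powers, and uniformity. {\em New York J. Math.} {\bf 2} (1996), 20--34.

\bibitem{ack} G.I. Arkhipov, V.N. Chubarikov and A.A. Karatsuba,
{\em Trigonometric sums in number theory and analysis}. De Gruyter, 2004.

\bibitem{bdg} J. Bourgain, C. Demeter and L. Guth, Proof of the main
conjecture in Vinogradov's mean value theorem for degrees higher than
three. {\em Ann. of Math.} {\bf 184} (2016), 633--682.

\bibitem{b-hb} T.D. Browning and D.R. Heath-Brown, Simultaneous equal sums
of three powers. {\em Diophantine geometry}, CRM Series {\bf 4}, Edizioni
della Normale, Pisa, 2007.

\bibitem{chm} L. Caporaso, J. Harris and B. Mazur, Uniformity of rational
points. {\em J. Amer. Math. Soc.} {\bf 10} (1997), 1--35.

\bibitem{d-w} M. Davidson and T.D. Wooley, Bombieri--Lang, Hypothesis
$K^*$, and Waring's problem. Preprint, Hexagon 2612.01182v2, 2026.

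\bibitem{g-z} S. Guo and R. Zhang, On integer solutions of
Parsell--Vinogradov systems. {\em Invent. Math.} {\bf 218} (2019), 1--81.

\bibitem{h-y} L. Huang and Y. Yu, Sharp discrete fractional integrals and
improving estimates for averages along higher powers. Preprint,
arXiv:2612.32825, 2026.

\bibitem{ppw} S.T. Parsell, S.M. Prendiville and T.D. Wooley, Near-optimal
mean value estimates for multidimensional Weyl sums. {\em Geom. Funct.
Anal.} {\bf 23} (2013), 1962--2024.

\bibitem{pila} J. Pila, Density of integral and rational points on
varieties. {\em Ast\'erisque} {\bf 228} (1995), 183--187.

\bibitem{p-w} Y. Polyanskiy and Y. Wu, Strong data-processing inequalities
for channels and Bayesian networks. arXiv:1508.06025.

\bibitem{s-w} P. Salberger and T.D. Wooley, Rational points on complete
intersections of higher degree, and mean values of Weyl sums. {\em J.
London Math. Soc.} {\bf 82} (2010), 317--342.

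\bibitem{sam} A. Samorodnitsky, On the entropy of a noisy function.
{\em IEEE Trans. Inform. Theory} {\bf 62} (2016), 5446--5464.

\bibitem{v-w} R.C. Vaughan and T.D. Wooley, A special case of Vinogradov's
mean value theorem. {\em Acta Arith.} {\bf 79} (1997), 193--204.

\bibitem{nested} T.D. Wooley, Nested efficient congruencing and relatives
of Vinogradov's mean value theorem. {\em Proc. London Math. Soc.}
{\bf 118} (2019), 942--1016.

\bibitem{paucity} T.D. Wooley, Paucity problems and some relatives of
Vinogradov's mean value theorem. {\em Math. Proc. Cambridge Philos. Soc.}
{\bf 175} (2023), 327--343.

\end{thebibliography}
\end{document}
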